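\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\PSPACE}{\textup{PSPACE}}
\newcommand{\NP}{\textup{NP}}
\newcommand{\PTIME}{\textup{P}}
\newcommand{\CAT}{\textup{CAT(0)}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\que}[1]{\langle #1\rangle}
\newcommand{\code}[1]{\ulcorner #1\urcorner}
\newcommand{\enc}[1]{[\![#1]\!]}
\newcommand{\sq}[4]{%
\begin{tikzpicture}[baseline=4mm,>=stealth]
\draw[->] (0,0)--(1,0) node[midway,below]{$#1$};
\draw[->] (0,0)--(0,1) node[midway,left]{$#2$};
\draw[->] (0,1)--(1,1) node[midway,above]{$#3$};
\draw[->] (1,0)--(1,1) node[midway,right]{$#4$};
\end{tikzpicture}}

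\title{Conjugacy in CAT(0) groups is PSPACE-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The conjugacy problem for a group asks whether two given words represent conjugate elements. In a \CAT{} group it is known to be decidable, by a search through exponentially many words, and it has been open whether this search can be avoided. We treat conjugacy as a reconfiguration problem, as Heijltjes and Houston did for proof equivalence in linear logic, and reduce Nondeterministic Constraint Logic to it. The outcome is a fixed \CAT{} group whose conjugacy problem is \PSPACE-complete and whose shortest conjugators have exponential length. Both statements match the general upper bounds. The group is a lattice in a product of two trees, and it can be chosen to be simple. In particular, conjugacy classes in \CAT{} groups and biautomatic groups have no efficiently computable canonical form in general, unless $\PTIME=\PSPACE$. The same conclusions hold for Garside groups.
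\end{abstract}

\maketitle

\section{Introduction}

Dehn's word and conjugacy problems \cite{Deh11} began as questions about curves on a surface: whether a loop can be contracted, and whether one loop can be deformed into another. Dehn answered both by means of hyperbolic geometry. A modern setting for such arguments is the class of \CAT{} groups, which includes the fundamental groups of all compact non-positively curved manifolds and complexes. Both problems are decidable in every such group \cite[Chapter III.$\Gamma$.1]{BH99}.

The solution to the conjugacy problem is not an efficient one. Convexity shows that if two words are conjugate, then one can be moved to the other in small steps, through words that are at most a constant factor longer. There are exponentially many such words, and the algorithm searches through them. The resulting bound on the length of a shortest conjugator is exponential too. The solution of Gersten and Short for biautomatic groups \cite{GS91} has the same shape, and so does Garside's solution for the braid groups \cite{Gar69}, which extends to all Garside groups \cite{DP99,Pic01}.

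In the familiar examples one can do much better. Conjugacy is decidable in linear time in hyperbolic groups \cite{EH06}, and in right-angled Artin groups and many of their subgroups \cite{CGW09}. Birman, Gebhardt and Gonz\'alez-Meneses \cite{BGG07} set out a programme for making Garside's method polynomial; it is aimed at braids, but much of it is developed for arbitrary Garside groups. On the other hand, slightly weaker hypotheses allow conjugacy to be undecidable. This happens for subgroups of a product of two free groups \cite{Mil71}, for combable groups \cite{Bri03}, and for groups with quadratic Dehn function \cite{OS20}. Two questions remain between these extremes. Does every \CAT{} group, or every biautomatic group, have a polynomial-time conjugacy algorithm? And is the exponential bound on conjugators ever attained? (See \cite{Sal12} for background on the second question.) We know of no earlier group in either class for which conjugacy was shown to be even \NP-hard, or for which conjugators were shown to need superpolynomial length.

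Our approach comes from proof theory. Heijltjes and Houston \cite{HH16} showed that the word problem for $*$-autonomous categories is \PSPACE-complete. They regarded it as a \emph{reconfiguration problem}, in which one asks whether two states of bounded size are connected by elementary moves, and they encoded in it the \emph{nondeterministic constraint logic} of Hearn and Demaine \cite{HD05}. Their encoding is sound because every reachable state, intended or not, can be decoded. From the hardness result they concluded that proofs in multiplicative linear logic have no tractable canonical form. We follow the same plan, with loops in a square complex as states, and with sliding a loop across a ring of squares as the move.

We obtain a single group, acting freely and cocompactly on a product of two trees, whose conjugacy problem is \PSPACE-complete and whose conjugator length function is exponential. This answers the second question, and answers the first in the negative unless $\PTIME=\PSPACE$. The group is \CAT, biautomatic, and has a $C(4)$--$T(4)$ small cancellation presentation. Two modifications give a simple group and a Garside group with the same behaviour.

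The difficulty is that non-positive curvature restricts how information can move. Read as a set of Wang tiles, a non-positively curved square complex is deterministic in all four diagonal directions \cite{KP99}, and the usual tiles for a Turing machine are not. Lukkarila \cite{Luk09} overcame this for the tiling problem of the plane. For products of trees the tiles must moreover be \emph{complete}, so that no tile can be left out in order to forbid a move. Equivalently, they must form a bireversible automaton \cite{GM05}, a condition that is not imposed in the hardness results for automaton groups of W\"achter and Wei\ss{} \cite{WW23}. We store data in a row of tiles that are linear over $\F_3$. Tiles of this kind are known from realisations of lamplighter groups \cite{BDR16,SS20}, and the effect of the Frobenius identity on them is familiar from linear cellular automata \cite{MOW84}. What we observe is that a row of $3^k$ such tiles behaves exactly as a queue. One further tile operates the queue, and illegal moves are excluded because the row then fails to close up into a ring.

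The results concern specially constructed groups. They say nothing about the braid groups themselves, and we do not know whether the examples can be made residually finite.

\section{Square complexes}

In this section we fix our terminology and recall the groups that we will use. A \emph{\CAT{} group} is a group that acts properly and cocompactly by isometries on a \CAT{} space. Such a group is finitely presented. We write $|g|$ for word length with respect to a finite generating set.

\begin{defi}[Conjugacy]
The \emph{conjugacy problem} for a finitely generated group is to decide, given words $u$ and $v$, whether $g^{-1}ug=v$ for some element $g$. The \emph{conjugator length} $\mathrm{CL}(n)$ is the least number such that any conjugate $u$ and $v$ with $|u|+|v|\le n$ have a conjugator $g$ with $|g|\le\mathrm{CL}(n)$.
\end{defi}

Neither the complexity of the problem, up to polynomial-time reductions, nor the property $\mathrm{CL}(n)=2^{\Theta(n)}$ depends on the generating set.

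Let $A$ and $B$ be disjoint finite sets of \emph{horizontal} and \emph{vertical} generators. A \emph{letter} is an element of $A^\pm=A\cup A^{-1}$ or of $B^\pm=B\cup B^{-1}$.

\begin{defi}
A \emph{square} is a relation $xy'=yx'$ with $x,x'\in A^\pm$ and $y,y'\in B^\pm$, drawn as follows.
\[
\sq{x}{y}{x'}{y'}
\]
Its \emph{corners} are the pairs of letters leaving its four vertices:
\[
(x,y),\qquad (x^{-1},y'),\qquad (x',y^{-1}),\qquad (x'^{-1},y'^{-1}).
\]
A set of squares is \emph{complete} if every pair in $A^\pm\times B^\pm$ occurs exactly once as a corner. The \emph{group} of a complete set has generators $A\cup B$ and the squares as relations.
\end{defi}

A \emph{tile} is a square whose four sides are generators, without inverses. A set of tiles is complete precisely when, for each of the four pairs of adjacent sides, any choice of generators on those sides belongs to exactly one tile.

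\begin{prop}[\cite{BM00b,Wis07}]\label{prop:normal}
Let $\Gamma$ be the group of a complete set of squares.
\begin{enumerate}
\item The universal cover of the presentation complex is a product $T_1\times T_2$ of regular trees, of degrees $2|A|$ and $2|B|$. The group $\Gamma$ is torsion-free, preserves the two factors, and acts freely and transitively on the vertices.
\item The subgroups generated by $A$ and by $B$ are the free groups $F(A)$ and $F(B)$. Every $g\in\Gamma$ is uniquely a product $wh$ with $w\in F(B)$ and $h\in F(A)$.
\item The reduced lengths $|g|_A$ of $h$ and $|g|_B$ of $w$ are the distances by which $g$ moves the base vertex in $T_1$ and in $T_2$, and $|g|=|g|_A+|g|_B$.
\end{enumerate}
\end{prop}

In particular $\Gamma$ is a \CAT{} group. Its presentation satisfies the small cancellation conditions $C(4)$ and $T(4)$, and it is biautomatic \cite{GS90}.

\section{Conjugacy as reconfiguration}

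The classical solution of the conjugacy problem already presents it as a question of connectivity in a large finite graph. We recall the argument, from \cite[Chapter III.$\Gamma$.1]{BH99}, to record the bounds that it gives.

\begin{prop}\label{prop:upper}
For every \CAT{} group the conjugacy problem is in \PSPACE, and $\mathrm{CL}(n)\le 2^{O(n)}$.
\end{prop}

\begin{proof}
Choose a base point $o$ in the space, and $D$ such that every point is within $D$ of the orbit of $o$. Let $S$ be the finite set of group elements that move $o$ by at most $2D+1$.

Suppose that $g^{-1}ug=v$, and let $n=|u|+|v|\ge1$. Choose points $o=o_0,\dots,o_k=go$ along the geodesic, at most $1$ apart, and elements $g_i$ with $d(o_i,g_io)\le D$, where $g_0=1$ and $g_k=g$. Then $g_i^{-1}g_{i+1}\in S$. The displacement function of $u$ is convex, so
\[
d(o,\,g_i^{-1}ug_i\,o)\ \le\ \max\{d(o,uo),\,d(o,vo)\}+2D .
\]
As the orbit map is a quasi-isometry, each $g_i^{-1}ug_i$ has length at most $Kn$, for a constant $K\ge1$.

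Form the graph on words of length at most $Kn$ in which two words are adjacent if they are conjugate by an element of $S$. We have shown that $u$ and $v$ are conjugate if and only if they are connected in this graph. It has $2^{O(n)}$ vertices, which bounds the conjugator length. Adjacency is in \NP, because \CAT{} groups satisfy a quadratic isoperimetric inequality \cite{BH99}. Connectivity is then in \PSPACE{} by Savitch's theorem \cite{Sav70}.
\end{proof}

For a lower bound we need an exact description of the moves. Fix a complete set of squares. Given a word $u$ over $A^\pm$ and a letter $y\in B^\pm$, there is a unique \emph{row} of squares with bottom $u$ and left side $y$: it is filled in from left to right, reflecting squares where necessary. If its top is $u'$ and its right side is $y'$, then $uy'=yu'$. The row is \emph{closed} if $y'=y$. In that case it is a ring of squares, and $y^{-1}uy=u'$.

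\begin{lem}\label{lem:rows}
Let $u$ and $v$ be words over $A^\pm$ with $g^{-1}ug=v$. Then there are words $u=u_0,u_1,\dots,u_k$, with $k\le|g|$, such that $u_{i-1}$ and $u_i$ are the bottom and top of a closed row for each $i$, and $u_k$ is conjugate to $v$ in $F(A)$.
\end{lem}

\begin{proof}
Write $g=wh$ as in Proposition~\ref{prop:normal}, with $w=y_1\dots y_k$ reduced. Stack rows on $u$ with left sides $y_1,\dots,y_k$. Let their tops be $u_1,\dots,u_k$, and let their right sides spell $w'=y_1'\dots y_k'$. Then $uw'=wu_k$. We also have $w^{-1}uw=hvh^{-1}$, and therefore
\[
w'^{-1}w=u_k^{-1}\,hvh^{-1}.
\]
This element lies in $F(B)\cap F(A)$, so it is trivial. Thus $u_k=hvh^{-1}$, and $w'=w$ in $F(B)$. The two words have the same length and $w$ is reduced, so they agree letter by letter. Hence every row is closed.
\end{proof}

\section{Encoding a queue}\label{sec:queue}

A row is determined by its bottom together with either one of its vertical sides. Whatever happens at one position must therefore be predictable both from the left and from the right. This is why a row cannot simply shift its contents along by one place. In this section we will see that it can do so after a linear change of coordinates.

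Let $V$ be a finite vector space over $\F_3$. The \emph{store tiles} have one copy of $V$ as horizontal generators and another as vertical generators. For $a,s\in V$ there is a tile
\[
\sq{a}{s}{a-s}{s+a}
\]
Any two adjacent sides determine $a$ and $s$. For the top and the right side this is because their sum is $2a$, and for the other pairs it is immediate. So the store tiles are complete.

Consider a row of $n$ store tiles, with left side $s_0$ and right side $s_n$. Call $s_n+s_0$ its \emph{input} and $s_n-s_0$ its \emph{output}. The output is the sum of the letters on the bottom, so it does not depend on $s_0$. The input is the output plus $2s_0$. Hence over a given bottom there is exactly one row with each input.

\begin{lem}\label{lem:delay}
Let $n$ be a power of $3$. In any stack of rows of $n$ store tiles, the output of row $t+n$ is the input of row $t$.
\end{lem}

\begin{proof}
In row $t$, let $a_i(t)$ be the bottom of the $i$th tile, and let $s_{i-1}(t)$ and $s_i(t)$ be its left and right sides. Then
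\[
s_i(t)=s_{i-1}(t)+a_i(t),\qquad a_i(t+1)=a_i(t)-s_{i-1}(t).
\]
Write $E$ for the shift operator, $(Ef)(t)=f(t+1)$. Since $-2=1$ in $\F_3$,
\[
(E-1)s_i=(E-1)s_{i-1}-s_{i-1}=(E+1)s_{i-1}.
\]
By induction, $(E-1)^ns_n=(E+1)^ns_0$ at every $t$ for which rows $t,\dots,t+n$ are present. As $n$ is a power of the characteristic, $(E\pm1)^n=E^n\pm1$. The equation becomes $E^n(s_n-s_0)=s_n+s_0$.
\end{proof}

\begin{defi}
For $q_1,\dots,q_n\in V$, let $\que{q_1\dots q_n}\in V^n$ be the top of the stack of $n$ rows that has bottom $0\dots0$ and successive inputs $q_1,\dots,q_n$.
\end{defi}

This word is computed by filling in $n^2$ tiles. For example, take $V=\F_3$ and $n=3$. Starting from $000$, four rows with inputs $1,0,0,0$ have tops
\[
111=\que{001},\qquad 102=\que{010},\qquad 121=\que{100},\qquad 000=\que{000},
\]
and outputs $0,0,0,1$. The symbol $1$ passes through the row in three steps, although no single tile carries it.

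\begin{prop}\label{prop:queue}
Let $n$ be a power of $3$. The map $\que{\,\cdot\,}$ is a bijection of $V^n$. For every $r\in V$, the row with bottom $\que{q_1\dots q_n}$ and left side $q_1-r$ has right side $-q_1-r$ and top $\que{q_2\dots q_nr}$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:delay}, any $n$ rows stacked on $\que{q_1\dots q_n}$ have outputs $q_1,\dots,q_n$. So the map is injective, and hence bijective.

The row in the statement has output $q_1$. Its right side is therefore $2q_1-r=-q_1-r$, and its input is $-2r=r$. By Lemma~\ref{lem:delay} again, any $n$ rows stacked above it have outputs $q_2,\dots,q_n,r$. Its top is $\que{q'}$ for some $q'\in V^n$, and the first paragraph gives $q'=q_2\dots q_nr$.
\end{proof}

\section{Constraint logic}

We now turn to the problem that we will encode. A \emph{constraint graph} is a graph of maximum degree $3$ whose edges have weight $1$ or $2$. A \emph{configuration} is an orientation in which the edges pointing to each vertex have total weight at least $2$. Two configurations are \emph{connected} if one can be turned into the other by reversing one edge at a time, passing only through configurations.

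Hearn and Demaine \cite{HD05} proved that deciding connectedness is \PSPACE-complete. We need the refinement of van der Zanden, which builds on work of Wrochna \cite{Wro18}. A graph has \emph{bandwidth} at most $\beta$ if its vertices can be numbered so that the numbers of adjacent vertices differ by at most $\beta$. For fixed $\beta$, such a numbering can be found in polynomial time when it exists \cite{Sax80}.

\begin{thm}[\cite{vdZ15}]\label{thm:ncl}
There is a constant $\beta$ such that it is \PSPACE-complete to decide whether two given configurations of a given constraint graph of bandwidth at most $\beta$ are connected.
\end{thm}

Bounded bandwidth lets us write configurations as words. By a \emph{rewriting system} we mean a finite alphabet and a finite set of rules $\rho\leftrightarrow\rho'$, where $\rho$ and $\rho'$ are non-empty words of equal length. A \emph{step} replaces a factor by the other side of a rule, in either direction. We write $w\sim w'$ if the two words are related by a sequence of steps.

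\begin{prop}\label{prop:system}
There is a rewriting system with the following two properties.
\begin{enumerate}
\item Deciding whether $w\sim w'$, for words of equal length, is \PSPACE-hard.
\item For each $m\ge1$ there are words $w\sim w'$ of length $m+1$ that are not related by fewer than $2^m-1$ steps.
\end{enumerate}
\end{prop}

\begin{proof}
We give one system for each property, and take their union over disjoint alphabets.

For (1), number the vertices of a constraint graph as in Theorem~\ref{thm:ncl}, and write a configuration as a word with one symbol for each vertex. The symbol of vertex $i$ has an entry for each incident edge $ij$. The entry records the offset $j-i$, the weight, the direction, and an index that distinguishes parallel edges. We admit only symbols in which the incoming weight is at least $2$. There are finitely many of these.

A rule applies to a factor of length $k+1$, where $1\le k\le\beta$, whose first and last symbols have entries with offsets $k$ and $-k$ and the same index. It reverses the direction in both entries, provided that the resulting symbols are admitted. The steps that apply to the word of a configuration are exactly its permitted edge reversals.

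For (2), take the alphabet $\{\mathtt0,\mathtt1,\mathtt2,\$\}$ and the rules
\[
\mathtt{02}\leftrightarrow\mathtt{10},\qquad
\mathtt{12}\leftrightarrow\mathtt{20},\qquad
\mathtt0\$\leftrightarrow\mathtt1\$,\qquad
\mathtt1\$\leftrightarrow\mathtt2\$ .
\]
Give the word $d_1\dots d_m\$$ the value $\sum_i d_i2^{m-i}$. The first two rules preserve the value, and the last two change it by $1$. Counting in binary, with the first two rules propagating the carries, shows that $\mathtt0^m\$\sim\mathtt1^m\$$. The values of these two words differ by $2^m-1$.
\end{proof}

\section{Encoding constraint logic}\label{sec:encoding}

Fix the rewriting system of Proposition~\ref{prop:system}, and let $\ell$ be the greatest length of a side of a rule. Identify the alphabet with a set of non-zero vectors in a finite vector space $V$ over $\F_3$. The vector $0$ will serve as a blank.

A word will circulate through a queue and a buffer of $\ell$ symbols, and rules will be applied in the buffer. The queue is a row of store tiles, and the buffer is one additional \emph{control tile}. The vertical side of a row names the instruction that the row is to carry out. Completeness forces us to provide a row for every instruction, whether it applies or not. We will arrange that the row is closed only when it does apply.

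\subsection{The complete encoding}

An \emph{instruction} is a quadruple $(c,q,r,c')$, with $c,c'\in V^\ell$ and $q,r\in V$, such that
\[
r\,c'=\tilde c\,q
\]
as words, where $\tilde c$ is either $c$ or the result of applying one rule to a prefix of $c$. Let $\Theta$ be the finite set of instructions.

A \emph{state} is a word $z=c\,q_1\dots q_n$ over $V$, where $c\in V^\ell$ and $n$ is a power of $3$. An instruction $(c,q_1,r,c')$ takes this state to $z'=c'\,q_2\dots q_n\,r$, and we write $z\to z'$. In other words, $z\to z'$ if $z'$ is obtained by optionally applying a rule to a prefix of $z$, and then moving the first symbol to the end.

\begin{defi}\label{def:group}
The horizontal generators $A$ are the \emph{store letters} $a\in V$ and the \emph{control letters} $[p]$ for $p\in V^\ell$. The vertical generators are $B=\Theta\times V\times\F_3$. For each vertical generator $(\theta,s,e)$, with $\theta=(c,q,r,c')$, there are tiles
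\[
\sq{a}{(\theta,s,e)}{a-s}{(\theta,\,s+a,\,e)}
\qquad
\sq{[p]}{(\theta,s,e)}{[p-c+c']}{(\theta,\,s-q,\,e+\chi)}
\]
for all $a\in V$ and $p\in V^\ell$. Here $\chi=0$ if $p=c$ and $s=-q-r$, and $\chi=1$ otherwise.
\end{defi}

\begin{lem}
These tiles are complete.
\end{lem}

\begin{proof}
Either horizontal side of a tile tells us which of the two kinds it is. The first kind consists of the store tiles of Section~\ref{sec:queue}, with $\theta$ and $e$ passing through unchanged. For the second kind, either vertical side gives $\theta$ and hence $s$. Either horizontal side then gives $p$, so that $\chi$ and finally $e$ are determined. Thus two adjacent sides belong to at most one tile. As there are $|A||B|$ tiles, they belong to exactly one.
\end{proof}

Let $\Gamma$ be the group of these tiles.

\begin{defi}
The \emph{code} of a state $z=p\,q_1\dots q_n$ is the horizontal word
\[
\code z=\que{q_1\dots q_n}\,[p].
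\]
For a non-empty word $w$ of the rewriting system, let $n$ be the least power of $3$ greater than its length. The \emph{encoding} $\enc w$ is the code of the state $w\,0\dots0$ of length $\ell+n$.
\end{defi}

The encoding is computable in polynomial time. Its length $n+1$ is even, and is linear in the length of $w$. By Proposition~\ref{prop:queue}, every word of $n$ store letters followed by one control letter is the code of exactly one state. It follows that if one horizontal side of a row is a code, then so is the other.

\begin{lem}\label{lem:closed}
There is a closed row with bottom $\code z$, top $\code{z'}$, and left side in $B$ if and only if $z\to z'$.
\end{lem}

\begin{proof}
Let $z=p\,q_1\dots q_n$, and consider the row with bottom $\code z$ and left side $(\theta,s,e)$, where $\theta=(c,q,r,c')$. Write $s=q_1-r_0$. By Proposition~\ref{prop:queue}, the store tiles have top $\que{q_2\dots q_nr_0}$, and the control tile has left side $(\theta,-q_1-r_0,e)$. The right side of the row is therefore
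\[
(\theta,\ -q_1-r_0-q,\ e+\chi).
\]
Its second component equals $s$ if and only if $q=-2q_1=q_1$. Given this, $\chi=0$ if and only if $p=c$ and $r_0=r$.

So the row is closed exactly when $\theta$ applies to $z$ and $s=q_1-r$. Its top is then $\que{q_2\dots q_nr}\,[c']$, the code of the state to which $\theta$ takes $z$.
\end{proof}

\subsection{Completeness}

\begin{lem}\label{lem:complete}
If $w\sim w'$, then $\enc w$ and $\enc{w'}$ are conjugate by an element of $F(B)$.
\end{lem}

\begin{proof}
It suffices to treat a single step. Starting from the state $w\,0\dots0$, move symbols from the front to the end until the factor to be rewritten is a prefix. Apply the rule as part of the next instruction, and continue to move symbols until the word has made one full turn. This leads to $w'\,0\dots0$. By Lemma~\ref{lem:closed}, each of these instructions is carried out by conjugation with a vertical generator.
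\end{proof}

\subsection{Soundness}

Conversely, we decode every word that can be reached from $\enc w$ by closed rows.

\begin{lem}\label{lem:sound}
Let $w$ and $w'$ have equal length, and suppose that $g^{-1}\enc w\,g=\enc{w'}$ in $\Gamma$. Then $w$ can be rewritten to $w'$ in at most $|g|$ steps.
\end{lem}

\begin{proof}
Take $u_0=\enc w,u_1,\dots,u_k$ from Lemma~\ref{lem:rows}. By induction each $u_i$ is the code of a state $z_i$. A closed row with left side in $B^{-1}$ is the reflection of one with left side in $B$. So Lemma~\ref{lem:closed} gives $z_{i-1}\to z_i$ or $z_i\to z_{i-1}$ for each $i$. In either case the two states, read as cyclic words, are equal or differ by one application of a rule.

The state $z_0$ contains a blank, and no rule involves blanks. Hence each $z_i$ is a cyclic shift of $w_i\,0\dots0$ for a unique word $w_i$ without blanks, of the same length as $w$. We have $w_0=w$, and consecutive words $w_i$ are equal or differ by one step.

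The words $u_k$ and $\enc{w'}$ contain no inverse letters and are conjugate in $F(A)$, so they are cyclic shifts of each other. Each has exactly one control letter, in the last position. They are therefore equal, and $w_k=w'$.
\end{proof}

\section{Simple groups and Garside groups}

In this section we carry the encoding over to two further groups.

\subsection{A simple group}

Burger and Mozes \cite{BM00b} showed how to enlarge a complete square complex so that its group becomes virtually simple. We follow their strategy. The additional point is that the new vertical generators must not create new conjugacies between codes.

For a complete set of squares and $(x,y)\in A^\pm\times B^\pm$, let $xy'=yx'$ be the square with this corner, suitably reflected, and put
\[
\sigma_x(y)=y',\qquad \tau_y(x)=x'.
\]
The \emph{local actions} are the permutation groups on $B^\pm$ and on $A^\pm$ generated by the $\sigma_x$ and by the $\tau_y$. The \emph{even subgroup} consists of the elements $g$ for which $|g|_A$ and $|g|_B$ are both even. It is the kernel of the \emph{parity map} onto $\Z/2\times\Z/2$. We use two published results. The first combines \cite[Propositions 3.3.1 and 3.3.2]{BM00a} with the normal subgroup theorem of \cite{BM00b}; see also \cite[Section 4]{Cap19}.

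\begin{thm}[Burger and Mozes]\label{thm:nst}
Consider the group of a complete set of squares with $|A|,|B|\ge3$. Suppose that it is not virtually a direct product of two free groups, and that both local actions contain the alternating group. Then in every subgroup of finite index, every non-trivial normal subgroup has finite index.
\end{thm}

\begin{thm}[Rattaggi \cite{Rat07}]\label{thm:rattaggi}
There is a complete set of squares, on six horizontal generators $A_\Sigma$ and four vertical generators $B_\Sigma$, whose group $\Sigma$ has a simple subgroup $\Sigma_0$ of index $4$.
\end{thm}

The group $\Sigma_0$ is infinite and perfect, so it is the even subgroup of $\Sigma$.

A \emph{signed permutation} of a set $X$ of generators is a permutation of $X^\pm$ that commutes with inversion. The group of signed permutations is generated by three elements. Let $\bar A$ be a copy of $A$, with $x\mapsto\bar x$ the involution that exchanges the two, and let $P_1,P_2,Q_1,Q_2$ be sets of three new generators each. Put
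\[
A^*=A\sqcup\bar A\sqcup A_\Sigma\sqcup P_1\sqcup P_2,\qquad
B^*=B\sqcup\{t_0,t_1\}\sqcup B_\Sigma\sqcup Q_1\sqcup Q_2 .
\]

\begin{defi}
The group $\Gamma^*$ has generators $A^*\cup B^*$ and the following squares.
\begin{enumerate}
\item On $A\times B$, the tiles of Definition~\ref{def:group}.
\item On $A_\Sigma\times B_\Sigma$, the squares of Theorem~\ref{thm:rattaggi}.
\item On $(A\cup\bar A)\times\{t_0,t_1\}$, the squares $x\,t_{i+\varepsilon(x)}=t_i\,\bar x$. Indices are taken modulo $2$, and $\varepsilon(x)$ is $1$ for control letters and their copies, and $0$ otherwise.
\item On $P_i\times(B^*\setminus Q_i)$, for $i=1,2$, the squares $x\,\pi_x(y)=y\,x$. Here the three maps $\pi_x$ with $x\in P_i$ generate the signed permutations of $B^*\setminus Q_i$.
\item On $(A^*\setminus(A\cup P_{3-i}))\times Q_i$, for $i=1,2$, the squares $x\,y=y\,\pi_y(x)$. Here the three maps $\pi_y$ with $y\in Q_i$ generate the signed permutations of $A^*\setminus(A\cup P_{3-i})$.
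\item For every remaining pair $(x,y)\in A^*\times B^*$, the square $xy=yx$.
\end{enumerate}
Let $\Lambda$ be the even subgroup of $\Gamma^*$.
\end{defi}

The sets of pairs named in (1)--(6) partition $A^*\times B^*$. On each of them, the given squares use every corner, with every choice of signs, exactly once. So this set of squares is complete.

\begin{lem}\label{lem:local}
Both local actions of $\Gamma^*$ are full symmetric groups.
\end{lem}

\begin{proof}
For $x\in P_i$ the permutation $\sigma_x$ is $\pi_x$, extended by the identity on $Q_i^\pm$. The sets $B^*\setminus Q_1$ and $B^*\setminus Q_2$ overlap and cover $B^*$, so the local action contains all signed permutations of $B^*$. In the same way, the $\tau_y$ with $y\in Q_1\cup Q_2$ give all signed permutations of $A^*\setminus A$. The permutation $\tau_{t_0}$ exchanges $A$ with $\bar A$ and fixes the other generators, and it commutes with inversion. So we also obtain all signed permutations of $A^*$.

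Now take a store letter $a\ne0$ and a generator $b=(\theta,s,e)$ with $s\neq0$. Reading the store tiles from the appropriate corners gives
\begin{align*}
\sigma_a(b)&=(\theta,a+s,e), & \sigma_a(b^{-1})&=(\theta,a-s,e)^{-1},\\
\tau_b(a)&=a-s, & \tau_b(a^{-1})&=(-a-s)^{-1}.
\end{align*}
Thus each local action contains an element that maps a pair of mutually inverse letters to a pair that is not mutually inverse. The transposition of the first pair is a signed permutation, so by conjugation the local action contains the transposition of the second pair. Conjugating these two by signed permutations yields all transpositions.
\end{proof}

\begin{prop}\label{prop:simple}
The group $\Lambda$ is simple.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:normal}(2), $\Sigma$ embeds in $\Gamma^*$. So $\Gamma^*$ contains an infinite simple group and is not residually finite. In particular it is not virtually a product of free groups. By Lemma~\ref{lem:local} and Theorem~\ref{thm:nst}, every non-trivial normal subgroup of $\Lambda$ has finite index, and so contains a normal subgroup of finite index in $\Gamma^*$. It remains to show that every homomorphism $f$ from $\Gamma^*$ to a finite group kills $\Lambda$.

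Such a homomorphism kills $\Sigma_0$. It therefore sends all of $A_\Sigma$ to one element $\xi$ and all of $B_\Sigma$ to one element $\eta$, where $\xi^2=\eta^2=1$ and $\xi\eta=\eta\xi$.

Fix distinct $b_1,b_2\in B_\Sigma$. Given $y\in B^*\setminus B_\Sigma$, choose $i$ with $y\notin Q_i$. By the squares (4), conjugation by a suitable word in $P_i$ fixes $b_1$ and takes $b_2$ to $y$. Hence $b_1y^{-1}$ is conjugate to $b_1b_2^{-1}\in\Sigma_0$, and $f(y)=\eta$. In the same way the squares (5) give $f(x)=\xi$ for all $x\in A^*\setminus A$. For $x\in A$, the squares (3) then give $f(x)=\eta\xi\eta^{-1}=\xi$. So $f$ factors through the parity map.
\end{proof}

\begin{lem}\label{lem:transfer}
Let $w$ and $w'$ have equal length. Then $\enc w$ and $\enc{w'}$ lie in $\Lambda$. If $w\sim w'$, they are conjugate in $\Lambda$. If they are conjugate by $g\in\Gamma^*$, then $w$ can be rewritten to $w'$ in at most $|g|$ steps.
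\end{lem}

\begin{proof}
Encodings are horizontal words of even length, so they lie in $\Lambda$. If $w\sim w'$, Lemma~\ref{lem:complete} gives a conjugator in $F(B)$. Should its length be odd, we multiply it by a generator in $B_\Sigma$, which commutes with all of $A$.

For the last statement, consider a row of $\Gamma^*$ whose bottom is a code. If its left side is in $B^\pm$, it is a row of $\Gamma$. If its left side is $t_i^{\pm1}$, then its right side is $t_{i+1}^{\pm1}$, because a code has exactly one control letter; such a row is not closed. Every other vertical letter commutes with $A$ by the squares (6), and gives a row whose top equals its bottom. So the closed rows of $\Gamma^*$ take codes only where those of $\Gamma$ do, and the proof of Lemma~\ref{lem:sound} applies unchanged.
\end{proof}

\subsection{A Garside group}

A \emph{Garside monoid} is a cancellative monoid $M$ with the following properties. It has a homomorphism to $\mathbb N$ that is positive away from the identity. It is a lattice under both left and right divisibility. Finally, it has an element $\Delta$ whose left and right divisors coincide, are finite in number, and generate $M$. A \emph{Garside group} is the group of fractions of such a monoid \cite{DP99}.

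We obtain one by adding a height coordinate to each tree. Constructions of this kind, for a wide range of spaces, are studied by Haettel and Huang \cite{HaHu24}. Let
\[
G=\{(g,i,j)\in\Gamma\times\Z^2 \;:\; i\equiv|g|_A\ \text{ and }\ j\equiv|g|_B \pmod 2\}.
\]
This is a subgroup of finite index in $\Gamma\times\Z^2$, so it is a \CAT{} group.

\begin{prop}\label{prop:garside}
The group $G$ is a Garside group.
\end{prop}

\begin{proof}
For a tree $T$ with base vertex $o$, let $L(T)$ be the set of pairs $(x,i)$, where $x$ is a vertex, $i\in\Z$, and $i\equiv d(o,x)\pmod2$. Order it by
\[
(x,i)\le(y,j)\iff d(x,y)\le j-i .
\]
We claim that $L(T)$ is a lattice. Let $(x,i)$ and $(y,j)$ be incomparable, and put $k=(d(x,y)+j-i)/2$. This is an integer between $0$ and $d(x,y)$. Let $z$ be the vertex at distance $k$ from $x$ on the geodesic to $y$. Then $d(y,z)=i+k-j$, so $(z,i+k)$ is an upper bound. If $(p,m)$ is any upper bound, then $z$ lies on the geodesic from $p$ to $x$ or on that from $p$ to $y$. In either case $d(p,z)\le m-(i+k)$. So $(z,i+k)$ is the join. Meets are obtained by negating heights.

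The group $G$ acts on the lattice $L(T_1)\times L(T_2)$, with $\Gamma$ acting on the trees and $\Z^2$ translating the heights. By Proposition~\ref{prop:normal} this action is free and transitive, and it preserves the order. Hence $G$ has a left-invariant lattice order, with positive cone
\[
M=\{(g,i,j)\in G \;:\; |g|_A\le i\ \text{ and }\ |g|_B\le j\}.
\]
On $M$ this order is left divisibility. Right divisibility is obtained from the opposite order by inversion in $G$, so it is a lattice order as well. The homomorphism $i+j$ is positive on $M\setminus\{1\}$.

The monoid $M$ is generated by the elements $(x,1,0)$ and $(y,0,1)$, for $x\in A^\pm$ and $y\in B^\pm$: write $g$ in normal form and pad it with cancelling pairs of letters. The element $\Delta=(1,2,2)$ is central, so its left and right divisors coincide. They are finite in number and include these generators. Every element of $G$ lies in $M$ after multiplication by a power of $\Delta$, so $G$ is the group of fractions of $M$.
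\end{proof}

\section{Conjugacy in CAT(0) groups is PSPACE-complete}

We can now put the parts together.

\begin{thm}
The conjugacy problem of every \CAT{} group is in \PSPACE. There is a \CAT{} group whose conjugacy problem is \PSPACE-complete under polynomial-time many-one reductions, and whose conjugator length is $2^{\Theta(n)}$. It can be chosen to be any one of the following:
\begin{enumerate}
\item the group of a complete set of squares;
\item a finitely presented, torsion-free, simple group that acts freely and cocompactly on a product of two trees;
\item a Garside group.
\end{enumerate}
\end{thm}

\begin{proof}
The upper bounds are Proposition~\ref{prop:upper}. The three groups are $\Gamma$, $\Lambda$ and $G$, which have the stated form by Propositions~\ref{prop:normal}, \ref{prop:simple} and~\ref{prop:garside}.

For words $w$ and $w'$ of equal length, Lemmas~\ref{lem:complete} and~\ref{lem:sound} give
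\[
w\sim w'\iff \enc w\text{ and }\enc{w'}\text{ are conjugate in }\Gamma .
\]
The encoding takes polynomial time, so conjugacy in $\Gamma$ is \PSPACE-hard by Proposition~\ref{prop:system}(1). The words of Proposition~\ref{prop:system}(2) have conjugate encodings of length $O(m)$, and by Lemma~\ref{lem:sound} every conjugator has length at least $2^m-1$. Hence $\mathrm{CL}(n)\ge2^{\Omega(n)}$.

For $\Lambda$ we use Lemma~\ref{lem:transfer} in the same way. Since $\Lambda$ has finite index in $\Gamma^*$, a word that represents an element of $\Lambda$ can be rewritten over generators of $\Lambda$ in linear time, and the two word lengths on $\Lambda$ agree up to constant factors.

For $G$, send a word $u$ of $N$ generators from $A$ to the element $(u,N,0)$, which is a product of $N$ generators of $M$. The projection $G\to\Gamma$ is surjective and $\Z^2$ is central. So $(u,N,0)$ and $(v,N,0)$ are conjugate in $G$ if and only if $u$ and $v$ are conjugate in $\Gamma$. The projection takes conjugators to conjugators and does not increase word length, so both lower bounds pass to $G$.
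\end{proof}

The elements of $\Gamma$ have a normal form that can be computed in quadratic time, by filling in squares. Its conjugacy classes admit nothing comparable.

\begin{cor}
Each of the following classes contains a group with \PSPACE-complete conjugacy problem and exponential conjugator length: \CAT{} groups, biautomatic groups, $C(4)$--$T(4)$ groups, and Garside groups. For such a group, unless $\PTIME=\PSPACE$, no polynomial-time function on words takes equal values exactly on conjugate words. Unless $\NP=\PSPACE$, conjugacy has no polynomial-size certificates that can be checked in polynomial time, however conjugators are represented.
\end{cor}

\begin{proof}
The group $\Gamma$ lies in the first three classes, and $G$ in the fourth. A function as described would place a \PSPACE-complete problem in \PTIME, and certificates would place it in \NP.
\end{proof}

\end{document}
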